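# Hamilton decompositions of hypergraphs: the Bailey–Stevens and wreath conjectures for large $n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $k\ge3$. We prove that every large vertex-regular $k$-uniform hypergraph with degree divisible by $k$ and minimum codegree at least $(2/3+\varepsilon)n$ decomposes into tight Hamilton cycles. More generally, it decomposes into any prescribed tight cycle factors of large girth. The constant $2/3$ is optimal for $k=3$. For $n$ large in terms of $k$, this proves the wreath conjecture of Baranyai and Katona, the Bailey–Stevens conjecture, and a conjecture of Kühn and Osthus on Hamilton $\ell$-cycles.

## 1. Introduction

A *$k$-graph* is a $k$-uniform hypergraph. A *(tight) cycle* is a $k$-graph whose edges are the sets of $k$ consecutive vertices in some cyclic order. A *cycle factor* is a spanning union of vertex-disjoint cycles, and its *girth* is the length of its shortest cycle. We write $\delta(H)$ and $\Delta(H)$ for the minimum and maximum *codegree*, that is, the number of edges containing a $(k-1)$-set. The word *degree* always refers to vertices.

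Suppose $s=k-\ell$ divides $n$. A *Hamilton $\ell$-cycle* consists of the $n/s$ edges $\{v_{is},\dots,v_{is+k-1}\}$ given by a cyclic order $v_0,\dots,v_{n-1}$. When $s=\gcd(n,k)$ it is called a *wreath*. There are three well-known conjectures about the complete $k$-graph $K_n^{(k)}$.

* **Baranyai and Katona** [3, 14], from the 1970s: $K_n^{(k)}$ decomposes into wreaths.
* **Bailey and Stevens** [2]: if $n\mid\binom nk$, then $K_n^{(k)}$ decomposes into tight Hamilton cycles.
* **Kühn and Osthus** [15]: if $n$ is large, $s\mid n$ and $\frac ns\mid\binom nk$, then $K_n^{(k)}$ decomposes into Hamilton $\ell$-cycles.

**Previous results.** The case $k=2$ is classical, and Baranyai's theorem [3] is the case $k\mid n$ of the wreath conjecture. Kühn and Osthus [15] obtained decompositions into the less restrictive Berge cycles. For tight Hamilton cycles, the best general result is the approximate decomposition theorem of Joos, Kühn and Schülke [13] (Theorem A below). Exact decompositions into cycles of bounded length are known at codegree $(2/3+o(1))n$ [16, 18].

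In November 2026, Cheng, Glock and Lane [5] decomposed regular $k$-graphs with $k\mid n$ and codegree $(1/2+o(1))n$ into perfect matchings. They list the Bailey–Stevens conjecture as open, and conjecture that the same codegree suffices for Hamilton decompositions [5, Conjecture 47].

**New results.**

**Theorem 1.** *For every $k\ge3$ and $\varepsilon>0$ there are $g$ and $n_0$ such that the following holds. Let $G$ be a $k$-graph on $n\ge n_0$ vertices with $\delta(G)\ge(2/3+\varepsilon)n$, in which every vertex has degree $kN$ for an integer $N$. Let $F_1,\dots,F_N$ be $n$-vertex cycle factors of girth at least $g$. Then $G$ decomposes into copies of $F_1,\dots,F_N$. In particular, $G$ decomposes into tight Hamilton cycles.*

**Corollary 2.** *All three conjectures above hold for every $k\ge3$ and all $n\ge n_0(k)$.*

**Proposition 3.** *For every large $n$ divisible by $9$ there is a regular $3$-graph on $n$ vertices, with degree divisible by $3$ and $\delta\ge 2n/3-3$, that has no decomposition into cycles.*

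Thus the threshold for $k=3$ is exactly $2/3$, and Conjecture 47 of [5] fails for $k=3$. Proposition 3 is a regular version of a construction of Piga and Sanhueza-Matamala [18]. Theorem 1 also proves the large-girth case of the hypergraph Oberwolfach conjecture of Glock, Kühn and Osthus [11]. We do not treat small $n$, and we do not know whether $2/3$ is optimal for $k\ge4$.

**Method.** Parts of our proof resemble the strategy by which Chatterjee, Ferber, Sales and Shurman [4] make an approximate edge-colouring theorem exact. They contract parts of edges so that completing colour classes becomes a bipartite matching problem. They cover a leftover by splitting it into small matchings and completing these at random, a step we adapt in Section 7. Finally, they repair the classes that miss the vertex of maximum degree, using edges reserved at that vertex.

We give *every* vertex $v$ a reserve of paths through $v$, and a bipartite matching hands these paths to the classes that miss $v$. This lets us splice short cycles into spanning cycles without regard to vertex sets, and repair the vertex sets afterwards (Section 6). The short cycles come from a sparse family fixed in advance (Section 5), an idea from the refined absorption of Delcourt and Postle [6].

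## 2. Notation and tools

Fix $k\ge3$. All constants may depend on $k$, and $a\ll b$ means that $a$ is sufficiently small in terms of $b$. We identify $k$-graphs with their edge sets. A $k$-graph is *divisible* if all its degrees are divisible by $k$. A *neighbour* of a $(k-1)$-set $S$ is a vertex $v$ such that $S+v$ is an edge.

A *tuple* is a sequence of $k-1$ distinct vertices. A *window* of a linear or cyclic sequence is a set of $k$ consecutive terms. A *path* is a sequence of distinct vertices whose windows are edges. The *ends* of a sequence are its first and last tuples, and its other terms are *interior*.

An $n$-vertex $k$-graph is *$(\alpha,\rho)$-good* if any two $(k-1)$-sets have at least $\alpha n$ common neighbours and any two degrees differ by at most $\rho n^{k-1}$. Its degrees are then $\Omega_\alpha(n^{k-1})$.

An indexed family of subsets of an $n$-set is *$\theta$-bounded* if every set $J$ with $0\le|J|\le k-1$ lies in at most $\theta n^{k-|J|}$ members. A $k$-graph with $\Delta\le\theta n$ is $\theta$-bounded. If the members of a $\theta$-bounded family have size at most $h$, their $k$-subsets form a $k$-graph with $\Delta\le h\theta n$.

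We use three known results.

**Theorem A** ([13, Theorem 1.3]). *Let $1/n,1/g,\rho\ll\alpha,\eta$. An $(\alpha,\rho)$-good $n$-vertex $k$-graph with minimum degree $r$ contains edge-disjoint copies of any $\lfloor(1-\eta)r/k\rfloor$ given cycle factors of girth at least $g$.*

**Theorem B** (Lo, Piga and Sanhueza-Matamala [16, Theorem 1.3]). *There is $\lambda_0=\lambda_0(k)$ such that the following holds for $\lambda\ge\lambda_0$, $\varepsilon>0$ and large $n$. Every divisible $n$-vertex $k$-graph $H$ with $\delta(H)\ge(2/3+\varepsilon)n$ and $\lambda\mid |H|$ decomposes into cycles of length $\lambda$.*

**Lemma C** (Montgomery [17]). *For every large $m$ there is a bipartite graph of maximum degree at most $100$, with classes $I$ and $Y\cup Z$, where $|I|=3m$ and $|Y|=|Z|=2m$, which has a perfect matching after the deletion of any $m$ vertices of $Z$.*

We also use the inequalities of Chernoff and McDiarmid, and the following form of Freedman's inequality [9]. If the conditional probabilities of a sequence of events, each given the past, always sum to at most $\mu$, then at least $2\mu$ of the events occur with probability at most $e^{-\mu/6}$.

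Throughout, put $q=k^2-1$ and $\lambda=\max(\lambda_0,q+2k)$.

## 3. Completing partial cycle factors

A *connector* from a tuple $A$ to a disjoint tuple $B$ is a sequence $Z$ of $q$ vertices such that $AZB$ is a path. Lemmas like the next one go back to [19, 12].

**Lemma 4.** *Let $1/m\ll\gamma\ll\alpha$. Let $W$ be a set of $m$ vertices of a $k$-graph in which any two $(k-1)$-sets have at least $\alpha m$ common neighbours in $W$. Then any two disjoint tuples $A,B$ have at least $\gamma m^q$ connectors in $W$.*

*Proof.* Greedily choose distinct vertices $a_j,b_j,w_j\in W\setminus(A\cup B)$, for $1\le j\le k-1$, as follows. First make $Aa_1\dots a_{k-1}$ and $b_1\dots b_{k-1}B$ paths. Then put $X_j=b_1\dots b_ja_{j+1}\dots a_{k-1}$, and let $w_j$ be a common neighbour of $X_{j-1}$ and $X_j$. Every window of
$$A\,X_0\,w_1\,X_1\,w_2\cdots w_{k-1}\,X_{k-1}\,B$$
is an edge, and there are $q$ terms between $A$ and $B$.

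With $t=3k-3$, the valid choices form a subset of $W^t$ of size at least $(\alpha m/2)^t$. By supersaturation [7, 8], this subset contains $\Omega_\alpha(m^{kt})$ products of $t$ disjoint $k$-sets. In each product, replace the occurrences of each coordinate in the displayed sequence by distinct vertices of its $k$-set. This gives a connector, and each connector arises from $O(m^{kt-q})$ products. ∎

A *segment* is a sequence of at least $k$ distinct vertices. It need not be a path. A *$b$-system* is a family $\mathcal P$ of vertex-disjoint segments, partitioned into *groups* that have at most $b$ vertices each.

Let $F$ be a cycle factor on $|V(H)|$ vertices. An *$F$-completion* of $\mathcal P$ in $H$ is an arrangement of $V(H)$ into cyclic sequences, with the cycle lengths of $F$, such that:

* every segment is an interval of one of the sequences;
* the segments of each group lie in the same sequence;
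* every window not contained in a segment is an edge of $H$.

These last windows are the *edges* of the completion.

The next lemma is similar in spirit to the completion step in [13]. Its proof uses the absorbers of [19], arranged in a reservoir path as in [1].

**Lemma 5.** *Let $\rho,1/K\ll\alpha$ and $1/n\ll1/g\ll\rho,1/b$. Let $H$ be an $(\alpha,\rho)$-good $n$-vertex $k$-graph, $\mathcal P$ a $b$-system on at most $\rho n$ vertices, and $F$ an $n$-vertex cycle factor of girth at least $g$. There is a random $F$-completion of $\mathcal P$ in which each $(k-1)$-set $S$ lies in an edge with probability at most*
$$Kn^{2-k}+K\sum_J n^{|J|-k+1}.\tag{1}$$
*The sum is over the nonempty $J\subseteq S$ contained in an end of a segment.*

*Proof.* Call a vertex *unused* if it is outside $\mathcal P$ and has not yet been placed. We use two random moves. An *extension* adds to one end of a sequence a uniformly random unused vertex that creates an edge. A *connection* adds a uniformly random connector on unused vertices.

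Suppose that all but $O(\rho n)$ vertices are unused. By Lemma 4, given the past, a move puts $j$ specified vertices in $j$ specified places with probability $O_\alpha(n^{-j})$.

*Step 1: placing the groups.* Put $w=(q+1)b+q+2k$. While groups remain, fill the cycles of $F$ one at a time as follows. Place whole groups on the current cycle, connecting each segment to the previous one, as long as groups remain and at least $w$ places are vacant. At least $q+2k$ places are then still vacant.

If at most $\rho n$ places are vacant, close the cycle by extensions followed by a connection. Otherwise the groups are exhausted. In that case extend the sequence by $k-1$ vertices at each end, call the result $P$, and leave this cycle *open*.

This step places at most $q\rho n+wn/g+\rho n+2k=O(\rho n)$ vertices outside $\mathcal P$. So the moves are always possible, and we do not run out of cycles.

*Step 2: a reservoir.* Skip this step if no cycle is open. Put $r=\lceil n^{1/(2k)}\rceil$. Choose disjoint sets $U_1,U_2$ of $r$ and $r^2$ unused vertices uniformly at random. Condition on the event, of probability $1-o(1)$, that any two $(k-1)$-sets have at least $\alpha|U_i|/2$ common neighbours in each $U_i$.

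For each $v\in U_1$ find a path $a_1\dots a_{k-1}b_1\dots b_{k-1}$ in $U_2$ that remains a path when $v$ is inserted in the middle. To do so, choose an edge $\{a_1,\dots,a_{k-1},v\}$. Then choose each $b_i$ as a common neighbour of
$$\{a_i,\dots,a_{k-1},b_1,\dots,b_{i-1}\}\quad\text{and}\quad\{a_{i+1},\dots,a_{k-1},v,b_1,\dots,b_{i-1}\}.$$
Choose these paths disjointly, and append them to $P$ using connectors in $U_2$. This needs only $O(r)$ vertices of $U_2$. Call the resulting sequence $P^+$.

*Step 3: the bulk.* Let $F'$ consist of the untouched cycles of $F$. If a cycle is open and has $x$ vacant places, add to $F'$ an extra cycle of length $x-r\ge\rho n/2$. The unused vertices outside $U_1$ number $|V(F')|$ and induce an $(\alpha/2,O(\rho))$-good $k$-graph. By Theorem A, it contains $\Omega_\alpha(n^{k-1})$ edge-disjoint copies of $F'$. Choose one uniformly.

If a cycle is open, cut the extra cycle at a uniformly random place to get a path $P'$. Join $P^+$ and $P'$ cyclically by two disjoint connectors in $U_1$. Insert the remaining vertices of $U_1$ into their paths from Step 2. We now have an $F$-completion.

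*The probability bound.* The pattern of places in Step 1 is deterministic. Each edge created there meets $V(\mathcal P)$ in a subset of one end, possibly empty. All later edges avoid $V(\mathcal P)$.

Put $J=S\cap V(\mathcal P)$. If $J\neq\emptyset$, then $S$ can be covered only if $J$ lies in an end. In that case $O(1)$ windows are relevant, and each contains $S$ with probability $O_\alpha(n^{|J|-k+1})$.

Now let $J=\emptyset$. Each of the at most $n$ windows from Step 1 contains $S$ with probability $O_\alpha(n^{1-k})$. Each of the at most $n$ edges containing $S$ lies in the chosen copy of $F'$ with probability $O_\alpha(n^{1-k})$.

Every other edge of the completion lies in $U_1\cup U_2\cup T$, where $T$ is an end of $P$ or $P'$. A given $j$-set lies in an end of $P$ with probability $O_\alpha(n^{-j})$. Given Step 1, it lies in $U_1\cup U_2$ with probability $O((r^2/n)^j)$. Given Steps 1 and 2, it lies in an end of $P'$ with probability $O_{\alpha,\rho}(n^{-j})$. Indeed, it lies in at most $n^{k-j}$ edges, while there are $\Omega_{\alpha,\rho}(n^k)$ choices of a copy and a cut. So these other edges cover $S$ with probability $O_{\alpha,\rho}((r^2/n)^{k-1})=o(n^{2-k})$. ∎

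**Lemma 6.** *Let $\theta\ll\zeta\ll\alpha$ and $1/n\ll1/g\ll\theta,1/b$. Let $H$ be an $(\alpha,\zeta)$-good $n$-vertex $k$-graph, and let $M\le\theta n^{k-1}$. For $c\in[M]$, let $\mathcal P_c$ be a $b$-system on at most $\zeta n$ vertices, and let $F_c$ be an $n$-vertex cycle factor of girth at least $g$. Suppose that the family of all ends in all the systems is $\theta$-bounded. Then there are $F_c$-completions of the $\mathcal P_c$ whose edge sets $E_c$ are pairwise disjoint and satisfy $\Delta(\bigcup E_c)\le\zeta n$.*

*Proof.* Apply Lemma 5 to each system in turn, in $H$ minus the edges already used. Stop if the used edges have maximum codegree above $\zeta n$. Until then the available $k$-graph is $(\alpha/2,2\zeta)$-good, so Lemma 5 applies with $K=K(\alpha)$.

For a $(k-1)$-set $S$, the bounds (1) sum to at most
$$KMn^{2-k}+K\sum_{\emptyset\ne J\subseteq S}\theta n^{k-|J|}n^{|J|-k+1}\le 2^kK\theta n\le\zeta n/4.$$
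By Freedman's inequality, with high probability every $S$ is covered by at most $\zeta n/2$ completions. Each completion has at most two edges containing $S$. So with high probability the process never stops. ∎

## 4. Cells

For a $k$-graph $H$, let $\mathbf d(H)$ be its degree vector modulo $k$. The coordinates of this vector sum to $0$ in $\mathbb Z_k$. A degree adjustment like (i) below also appears in [16].

**Lemma 7.** *Let $1/m\ll\varepsilon$, and let $H$ be an $m$-vertex $k$-graph with $\delta(H)\ge(2/3+\varepsilon)m$.*

*(i) Every $x\in\mathbb Z_k^{V(H)}$ with coordinate sum $0$ equals $\mathbf d(H')$ for some $H'\subseteq H$ of maximum degree $O(\sqrt m)$.*

*(ii) If $H$ is divisible, it decomposes into cycles of lengths $\lambda$ and $\lambda+1$.*

*Proof.* By greedy extension and Lemma 4, every edge lies on cycles of both lengths that avoid any given $o(m)$ other vertices. This remains true after deleting a subgraph of maximum degree $o(m)$.

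For (ii), remove fewer than $\lambda$ vertex-disjoint cycles of length $\lambda+1$, so that $\lambda$ divides the number of remaining edges. Then apply Theorem B.

For (i), take partial sums along an ordering of the vertices. This writes $x$ as a sum of fewer than $km$ vectors $\mathbf 1_u-\mathbf 1_v$, with each vertex appearing in at most $2k$ of them. For each such vector choose a $(k-1)$-set $S$ with $S+u,S+v\in H$: pick $k-2$ vertices freely, and then a common neighbour. Choose a cycle $C$ of length $\lambda$ through $S+v$ that avoids $u$. Replacing $S+v$ by $S+u$ in $C$ gives a $k$-graph with degree vector $\mathbf 1_u-\mathbf 1_v$ modulo $k$.

Make these choices one at a time, using new edges. Apart from $u$ and $v$, avoid the $O(\sqrt m)$ vertices already used at least $\sqrt m$ times. The maximum degree of the union then stays $O(\sqrt m)$. ∎

From here to the end of Section 7, $G$ is as in Theorem 1 and $V=V(G)$. In Sections 4–6, constants in $O(\cdot)$ may also depend on $\varepsilon$.

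Call $W\subseteq V$ *typical* if $\delta(G[W])\ge(2/3+\varepsilon/2)|W|$ and the degrees of $G[W]$ differ by at most $|W|^{k-5/4}$. A *cell* with *root* $Q$ is a typical set $W=Q\cup Y$ with $Y\cap Q=\emptyset$. Its *cell graph* consists of the edges of $G[W]$ not contained in $Q$. The next lemma is a variant of the rooted embedding lemmas of [10].

**Lemma 8.** *Let $1/n\ll\theta\le1/C$ and $1/C\ll1/y\ll1/h,\varepsilon$. Let $(Q_i)_{i\in I}$ be a $\theta$-bounded family of sets of size at most $h$, and let $Z$ be a $k$-graph on $V$ with $\Delta(Z)\le\theta n$. We can choose, one at a time, cells $Q_i\cup Y_i$ with $|Y_i|=y$ that form a $C\theta$-bounded family, and whose cell graphs are edge-disjoint from each other and from $Z$. We may also require the following.*

*(a) Each $Y_i$ avoids a given set of at most $n/C$ vertices, which may depend on the earlier choices.*

*(b) The family $(Q'_j\cup\bigcup_{i\in I_j}Y_i)_j$ is $C\theta$-bounded. Here $(Q'_j)$ is a given $\theta$-bounded family, the $I_j\subseteq I$ are given sets of size at most $h$, and each $i$ lies in at most $h$ of them.*

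*Proof.* For a uniformly random $y$-set $Y\subseteq V\setminus Q_i$, the set $Q_i\cup Y$ is typical with probability at least $0.9$. To see this, sample $y$ vertices independently; collisions have probability $o(1)$. Apply McDiarmid's inequality to each degree and codegree, conditioning on the vertices that define it. As $G$ is regular, the expected degrees agree up to $O(hy^{k-2})$. There are $O(y^{k-1})$ conditions, each failing with probability $e^{-\Omega(\sqrt y)}$.

Put $C_0=7h^2(1+4hy)^k$. Choose each $Y_i$ uniformly among the $y$-sets that give a cell, respect edge-disjointness and satisfy (a). If the cells chosen so far cease to be $C_0\theta$-bounded, stop and let the remaining $Y_i$ be empty.

Before we stop, $Z$ and the earlier cell graphs together have maximum codegree at most $(1+(h+y)C_0)\theta n$. A uniform $Y$ puts one of their edges in the new cell graph with probability $O_{h,y}(\theta)$. It violates (a) with probability at most $2y/C$. So at least half of all $y$-sets are allowed, and for every set $S$,
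$$\Pr(S\subseteq Y_i\mid\text{past})\le(4y/n)^{|S|}.\tag{2}$$

We show that the family in (b) is $C_0\theta$-bounded with high probability. Split the indices $j$ into $h^2$ classes, within each of which the sets $I_j$ are disjoint. Fix a class and a set $J$ with $|J|\le k-1$. Let $\mathcal E_j$ be the event that the $j$th member contains $J$, and put $p_j=(4hy/n)^{|J\setminus Q'_j|}$.

Assign the vertices of $J\setminus Q_j'$ to indices in $I_j$ in all possible ways, and apply (2). This shows that any distinct events $\mathcal E_{j_1},\dots,\mathcal E_{j_t}$ of the class all occur with probability at most $p_{j_1}\cdots p_{j_t}$. Moreover,
$$\sum_jp_j\le\sum_{J'\subseteq J}\theta n^{k-|J'|}(4hy/n)^{|J\setminus J'|}\le\mu:=(1+4hy)^k\theta n^{k-|J|}.$$
So at least $t=\lceil6\mu\rceil$ of the events occur with probability at most $\mu^t/t!\le2^{-\theta n}$. A union bound over the classes and the sets $J$ proves the claim.

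The same argument with $I_j=\{j\}$ and $Q_j'=Q_j$ shows that, with high probability, the cells are $C_0\theta$-bounded and we never stop. ∎

We always take $y$ large. Then Lemma 7(i) shows that the cell graph of a cell $W$ has a divisible spanning subgraph of minimum codegree at least $(2/3+\varepsilon/4)|W|$. Fix one, and call it the *core* of the cell.

## 5. A sparse family of short cycles

Call $X\subseteq G$ a *$p$-reserve* if $\Delta(X)\le2pn$ and any three $(k-1)$-sets have a common neighbour in $X$.

**Lemma 9.** *Let $1/n\ll p\ll\varepsilon$, and let $X$ be a $p$-reserve. There are a divisible $R\subseteq G-X$ with $\Delta(R)=O(pn)$ and a family $\mathcal C$ of cycles in $X\cup R$, of lengths $\lambda$ and $\lambda+1$, such that:*

* *the vertex sets of the cycles in $\mathcal C$ form an $O(p)$-bounded family;*
* *for every divisible $L\subseteq X$, the $k$-graph $L\cup R$ decomposes into members of $\mathcal C$.*

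*Proof.* For every pair $uv$, list the edges of $X$ that contain it as $e_1,\dots,e_t$. For $1\le i<t$, create a *wire* with root $\{u,v\}$ joining $e_i$ to $e_{i+1}$. Each $e\in X$ meets at most $k^2$ wires, and their roots lie in $e$. So the roots form an $O(p)$-bounded family.

By Lemma 8, give each wire $w$ a cell whose cell graph avoids $X$. Let $D_w$ be its core. For $e\in X$, let $Q_e$ be the union of $e$ and the cells of the wires meeting $e$. By Lemma 8(b), we may assume that $(Q_e)$ is $O(p)$-bounded.

Apply Lemma 8 again, with larger $h$ and $y$, to get cells $W_e$ with roots $Q_e$ and cores $D_e$. Their cell graphs are chosen to avoid $X$ and all the $D_w$. Let $R$ be the union of all the cores. Let $\mathcal C$ consist of the cycles of lengths $\lambda$ and $\lambda+1$ in $X\cup R$ that lie inside some $W_e$. Cells have bounded size, so the bounds on $R$ and $\mathcal C$ hold.

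Now let $L\subseteq X$ be divisible. A *flow* is a $\mathbb Z_k$-valued function on ordered pairs of distinct vertices with $f(u,v)=-f(v,u)$. Its *boundary* is
$$\partial f=\sum_{\{u,v\}}f(u,v)(\mathbf 1_u-\mathbf 1_v).$$

*Claim. There are flows $f_e$, for $e\in X$, such that $f_e$ is supported on pairs inside $e$, $\partial f_e=\mathbf d(L\cap\{e\})$, and $\sum_ef_e=0$.*

The first two conditions can be met because $|e|=k$. Since $L$ is divisible, $f=\sum f_e$ then has boundary zero. Hence $f$ is a sum of unit flows around triangles. Indeed, subtracting triangles through a fixed vertex clears all pairs that avoid this vertex, and zero boundary forces the rest to vanish.

For a triangle $uvw$, extend its three pairs to $(k-1)$-sets, and let $z$ be a common neighbour of these in $X$. The flow around $uvw$ is the sum of the flows around $uvz$, $vwz$ and $wuz$. Each of these triangles lies in an edge of $X$. So $f$ is a sum of triangle flows, each inside some $e\in X$. Subtracting each from the corresponding $f_e$ changes no boundary, and proves the claim.

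Consider a pair $uv$ with list $e_1,\dots,e_t$. Put $s_i=\sum_{j\le i}f_{e_j}(u,v)$, so that $s_0=s_t=0$. By Lemma 7(i), the core of the $i$th wire has a subgraph with degree vector $-s_i(\mathbf 1_u-\mathbf 1_v)$. Give this subgraph to $e_i$. Give the rest of the core, which has degree vector $s_i(\mathbf 1_u-\mathbf 1_v)$, to $e_{i+1}$.

From the wires of $uv$, the edge $e_i$ receives total degree vector $-f_{e_i}(u,v)(\mathbf 1_u-\mathbf 1_v)$. Summing over pairs, each $e$ receives a $k$-graph $H_e$ inside $Q_e$ with $\mathbf d(H_e)=-\partial f_e$. Therefore
$$D_e\cup H_e\cup(L\cap\{e\})$$
is a divisible $k$-graph on $W_e$ with minimum codegree at least $(2/3+\varepsilon/4)|W_e|$. These $k$-graphs partition $L\cup R$. By Lemma 7(ii), each decomposes into members of $\mathcal C$. ∎

## 6. The absorber

**Lemma 10.** *Let $1/n\ll1/g\ll p\ll\beta\ll\varepsilon$ and $M=\lfloor\beta n^{k-1}\rfloor$. Let $X$ be a $p$-reserve, let $0\le d\le pn^{k-1}$ be an integer, and let $F_1,\dots,F_M$ be $n$-vertex cycle factors of girth at least $g$. There is $A\subseteq G-X$ such that:*

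* *$\Delta(A)\le\varepsilon n/2$, and every vertex of $V$ has degree $k(M-d)$ in $A$;*
* *if $L\subseteq X$ and every vertex of $V$ has degree $kd$ in $L$, then $A\cup L$ decomposes into copies of $F_1,\dots,F_M$.*

*Proof.* Take $R$ and $\mathcal C$ from Lemma 9. We call the elements of $[M]$ *colours*.

*Step 1: switches.* By Lemma 8, give each $C\in\mathcal C$ a cell with root $V(C)$ whose cell graph avoids $X\cup R$. Write the cyclic order of $C$ as $T_1T_2Z$, where $T_1$ and $T_2$ are tuples. Taking common neighbours one at a time, find a tuple $T$ in the cell, outside $V(C)$, such that $T_1T$ and $T_2T$ are paths. Define two pairs of paths:
$$\text{off:}\quad T_1T,\ \ T_2T;\qquad\qquad\text{on:}\quad T_1T_2T,\ \ T_2ZT_1T.$$
They have the following properties.

* Each on-path has the same ends as the corresponding off-path.
* The two on-paths decompose the union of $C$ and the two off-paths.
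* The off-paths have no interior vertices, and the interiors of the on-paths partition $V(C)$.

*Step 2: a bipartite graph for each vertex.* For $v\in V$, put $a_v=d+\deg_R(v)/k$. Choose $m=\Theta(pn^{k-1})$ so that, for every $v$, it is at least $a_v$ and at least the number of cycles of $\mathcal C$ through $v$.

For each $v$, take a copy of the graph in Lemma C and delete $m-a_v$ vertices of its class $Z$. Call the result $\Gamma_v$. It has $3m$ *tokens* on one side and $3m+a_v$ *sockets* on the other, and no isolated vertices. Label distinct remaining vertices of its class $Z$ by the pairs $(v,C)$ with $C\in\mathcal C$ and $v\in V(C)$. Then:

$$\Gamma_v\text{ has a perfect matching after any }a_v\text{ labelled sockets are deleted.}\tag{3}$$

*Step 3: assigning colours.* Create an *item* for each on-path, namely its vertex set. Also create an item $\{v\}$ for each unlabelled socket of $\Gamma_v$. An unlabelled socket *belongs* to its own item. The socket $(v,C)$ *belongs* to the item of the on-path of $C$ that has $v$ in its interior.

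Items have bounded size. There are $O(pn^k)$ of them, and each vertex lies in $O(pn^{k-1})$. Colour the items greedily so that items of the same colour are disjoint and each colour is used at most $\lceil\sqrt p\,n\rceil$ times. At each step only $O(\sqrt p\,n^{k-1})<M$ colours are forbidden.

Give each socket the colour of its item. The sockets of $\Gamma_v$ belong to distinct items containing $v$, so they have distinct colours.

*Step 4: the paths reserved at each vertex.* By Lemma 8, give each token $t$ of each $\Gamma_v$ a cell $\{v\}\cup Y_t$ with root $\{v\}$. Choose the cell graphs to avoid $X$, $R$ and the off-paths.

For every colour $c$ of a socket adjacent to $t$, require $Y_t$ to avoid all items of colour $c$. Require it also to avoid every earlier $Y_{t'}$ for which $t'$ is adjacent to a socket of colour $c$. This forbids $O(\sqrt p\,n)$ vertices, as Lemma 8(a) permits.

Fix disjoint tuples $S_t,S_t'$ in $Y_t$. In the cell of $t$, find $\deg_{\Gamma_v}(t)\le100$ edge-disjoint paths from $S_t$ to $S_t'$. One of them, the *full* path, has vertex set $Y_t\cup\{v\}$. The others, the *empty* paths, have vertex set $Y_t$.

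To find these paths, apply Lemma 5 repeatedly to $G[Y_t\cup\{v\}]$ or $G[Y_t]$, with the earlier paths removed. Use the single segment $S_t'S_t$, and let $F$ be a Hamilton cycle. The lemma applies with $\alpha=1/4$ because the cell is large and typical.

*Step 5: completing the colours.* For each colour $c$, form a system $\mathcal P_c$ with one group for each item of colour $c$. The group contains:

* the on-path, if the item comes from one;
* for each token $t$ adjacent to a socket belonging to the item, an ordering of $Y_t$ that starts with $S_t$ and finishes with $S_t'$.

If the item is a singleton $\{v\}$, insert $v$ into the interior of one of these orderings.

By Steps 3 and 4, the segments of $\mathcal P_c$ are disjoint. Each group has $O(1)$ vertices, and each system has $O(\sqrt p\,n)$ vertices. Each cell from Steps 1 and 4 gives rise to $O(1)$ ends, all inside that cell. So the family of all ends is $O(p)$-bounded.

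Obtain $H$ from $G$ by deleting $X$, $R$, the off-paths, and the full and empty paths. The deleted edges have maximum codegree $O(pn)$. Apply Lemma 6 to $H$ with $\alpha=1/4$, $\theta=\beta$ and $\beta\ll\zeta\ll\varepsilon$. This gives $F_c$-completions of the $\mathcal P_c$ with disjoint edge sets $E_c$.

Let $A$ be the union of $R$, the off-paths, the full and empty paths, and all the $E_c$. Then $A\subseteq G-X$ and $\Delta(A)\le\varepsilon n/2$. Note that replacing a segment by another sequence with the same ends does not change the edge set $E_c$ of its completion.

*The degrees of $A$.* In the completions, replace every on-path by its off-path. Replace the segments arising from each token by the paths of that token, using an arbitrary bijection. We obtain cyclic sequences, possibly with repeated vertices, whose windows list every edge of $A-R$ exactly once.

Originally $v$ occurred $M$ times. It has lost one occurrence for each socket of $\Gamma_v$ and gained one for each token. So it now occurs $M-a_v$ times. Each occurrence lies in $k$ windows, so
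$$\deg_A(v)=k(M-a_v)+\deg_R(v)=k(M-d).$$

*Absorption.* Let $L\subseteq X$ have all degrees equal to $kd$. By Lemma 9, $L\cup R$ has a decomposition $\mathcal C_L\subseteq\mathcal C$. Each vertex $v$ lies on exactly $a_v$ of its cycles. Keep the on-paths of the cycles in $\mathcal C_L$, and replace all other on-paths by their off-paths.

In each $\Gamma_v$, delete the sockets $(v,C)$ with $C\in\mathcal C_L$, and take a perfect matching by (3). Each token gave rise to one segment for each of its neighbours in the original graph $\Gamma_v$. Replace the segment corresponding to its matched socket by its full path. Replace its other segments by its empty paths, using each once.

The windows of the resulting cyclic sequences list every edge of $A\cup L$ exactly once. It remains to check their vertex sets. Consider a socket of $\Gamma_v$ and the group of its item. If the socket was deleted, then $v$ remains in the on-path, and the group receives no full path of $\Gamma_v$. Otherwise the original occurrence of $v$ has been removed, and the group receives exactly one full path of $\Gamma_v$.

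No other vertices enter or leave any group. So every group has its original vertex set, without repetitions. Each group lies in one cyclic sequence, so all cycle lengths are unchanged. Hence colour $c$ is a copy of $F_c$. ∎

## 7. Proof of Theorem 1

The leftover from Theorem A has small degrees, but it may have large codegrees. The next lemma deals with this.

**Lemma 11.** *Let $0<\eta<1$, and let $B$ be an $n$-vertex $k$-graph with maximum degree at most $\eta n^{k-1}$. The vertices of each edge can be ordered so that the ends of the resulting segments form an $O(\eta^{1/k})$-bounded family.*

*Proof.* Put $\sigma=\eta^{1/k}$. Call a set $I$ with $|I|\le k-1$ *heavy* if it lies in more than $(\sigma n)^{k-|I|}$ edges, and *light* otherwise. Sets of size at most one are light.

If an edge contains a heavy set, choose a minimal heavy subset $I$ of it, and put two vertices of $I$ first and last. Then neither end contains $I$. Order the other edges arbitrarily.

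Fix $J$ with $|J|\le k-1$. If $J$ lies in an edge with no heavy subset, then $J$ is light. So at most $\sigma n^{k-|J|}$ such edges contain $J$.

If $J$ lies in an end of any other edge, then the chosen set $I$ is not contained in $J$. By minimality, $I_0=I\cap J$ is light. Fix a light $I_0\subseteq J$ and the size $j=|I\setminus I_0|\ge1$. By double counting, there are at most $2^k(\sigma n)^j$ choices for the heavy set $I$. For each, at most $n^{k-|J|-j}$ edges contain $I\cup J$. Summing over $I_0$ and $j$ gives $O(\sigma n^{k-|J|})$ edges. ∎

*Proof of Theorem 1.* Choose
$$1/n\ll1/g\ll\eta\ll\xi\ll\zeta\ll p\ll\beta\ll\varepsilon.$$
Note that $N=\Theta(n^{k-1})$ and $kN\le n^{k-1}/2$.

*The reserve and the absorber.* Include each edge of $G$ in $X$ independently with probability $p$. Any three $(k-1)$-sets have at least $3\varepsilon n$ common neighbours in $G$. So we can fix an outcome in which $X$ is a $p$-reserve, is $(p^3\varepsilon,\zeta)$-good, and has all degrees $pkN+o(N)$.

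Apply Lemma 10 with $M=\lfloor\beta n^{k-1}\rfloor$, $d=\lfloor(p-\xi)N\rfloor$ and the factors $F_1,\dots,F_M$. Let $A$ be the resulting absorber.

*Most of the factors.* The $k$-graph $G'=G-X-A$ has minimum codegree at least $2n/3$. All its degrees are $kD+o(N)$, where $D=N-M-\xi N$. So $G'$ is $(1/3,o(1))$-good. By Theorem A, it contains edge-disjoint copies of the next $\lfloor(1-\eta)D\rfloor$ factors. The uncovered part $B$ of $G'$ has maximum degree at most $\eta n^{k-1}$.

*Covering the leftover.* The number of factors not yet assigned is
$$M'=N-M-\lfloor(1-\eta)D\rfloor,\qquad\text{and}\qquad \xi N\le M'\le2\xi N\le\xi n^{k-1}.$$
Greedily partition $B$ into $M'$ matchings, possibly empty, with at most $\lceil\sqrt\eta\,n\rceil$ edges each. At each step only $O(\sqrt\eta\,n^{k-1})<M'$ matchings are unavailable.

Order the edges of $B$ by Lemma 11. Each matching becomes a $k$-system in which every edge is its own group, and the family of all ends is $\xi$-bounded. Apply Lemma 6 in $X$ with $\theta=\xi$. It extends the matchings to edge-disjoint copies of the remaining $M'$ factors.

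*Absorbing the rest.* We have found edge-disjoint copies of $F_{M+1},\dots,F_N$ in $G-A$ that cover $G'$. The uncovered part $L$ of $G-A$ lies in $X$, and every vertex has degree
$$kN-k(M-d)-k(N-M)=kd$$
in $L$. By Lemma 10, $A\cup L$ decomposes into copies of $F_1,\dots,F_M$. ∎

## 8. The conjectures and the lower bound

*Proof of Corollary 2.* Let $1\le s\le k$ with $s\mid n$, and suppose that $t=\frac sn\binom nk$ is an integer. We decompose $K_n^{(k)}$ into Hamilton $(k-s)$-cycles. Write $t=sN+r$ with $0\le r<s$. The degree of $K_n^{(k)}$ is $tk/s=kN+rk/s$, so $s\mid rk$.

Partition the vertices into equal classes $V_c$, for $c\in\mathbb Z_s$. For $0\le j<r$, independently choose a uniformly random order $v_0,\dots,v_{n-1}$ with $v_i\in V_{i+jk}$ for all $i$. Let $C_j$ be its Hamilton $(k-s)$-cycle.

The degree in $C_j$ of a vertex of $V_c$ is the number of integers in $[jk,jk+k-1]$ congruent to $c$ modulo $s$. So every vertex has total degree $rk/s$ in $C_0,\dots,C_{r-1}$. The expected number of edges shared by two of these cycles is $O(n^{2-k})=o(1)$, so we may choose them edge-disjoint.

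Deleting them leaves a $kN$-regular $k$-graph with minimum codegree $n-O(1)$. By Theorem 1, it decomposes into tight Hamilton cycles. Each of these splits into $s$ Hamilton $(k-s)$-cycles, according to the starting positions of its edges modulo $s$.

This proves the Kühn–Osthus conjecture, and the case $s=1$ is the Bailey–Stevens conjecture for large $n$. For wreaths, take $s=\gcd(n,k)$. We have $\frac ks\binom nk=\frac ns\binom{n-1}{k-1}$, and $k/s$ is coprime to $n/s$. So $\frac ns\mid\binom nk$ holds automatically. ∎

*Proof of Proposition 3.* Partition the vertices into equal parts $V_0,V_1,V_2$. Let $G_0$ consist of all triples that do not meet all three parts. It is regular. Describe the type of an edge by the parts containing its vertices. Give weight $w(e)=1$ to edges of type $112$, weight $-1$ to edges of type $122$, and weight $0$ to all others. The total weight of $G_0$ is $0$.

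Let $\phi(x,y)$ equal $1$ on $V_1\times V_2$, $-1$ on $V_2\times V_1$, and $0$ elsewhere. Every ordering $xyz$ of an edge of $G_0$ satisfies
$$w(xyz)\equiv\phi(y,z)-\phi(x,y)\pmod 3.$$
This is immediate for the six patterns $112,121,211,122,212,221$. Every other edge misses $V_1$ or $V_2$, and then both sides vanish. Summing around a cycle shows that every cycle in $G_0$ has weight divisible by $3$.

Delete a perfect matching consisting of one edge of each of the types $112$, $220$ and $001$, together with edges inside the parts. Then delete at most two further perfect matchings, with all edges inside the parts, to make the degree divisible by $3$. The resulting $3$-graph is regular, has minimum codegree at least $2n/3-3$, and has total weight $-1$. So it has no decomposition into cycles. ∎
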